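# The existence of spatially periodic instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact simple gauge group, every flat three-torus and every 't Hooft flux, we determine which flat limits and charges occur for finite energy instantons on $\mathbb R\times T^3$. Every positive charge allowed by the Chern–Simons invariants of the limits occurs, with one exception: charge one with equal limits, for $SU(N)$ and $Sp(N)$ without flux. In particular, any two components of the space of commuting triples are joined by an instanton, and $E_8$ has an instanton of charge $1/30$.

## 1 Introduction

Let $G$ be a compact, simply connected, simple Lie group of rank $r$ with center $Z$. Let $T^3=\mathbb R^3/\Lambda_3$ be any flat torus, let $e_1,e_2,e_3$ be a basis of $\Lambda_3$, and put $X=\mathbb R_t\times T^3$. Fix elements $c_{jk}=c_{kj}^{-1}\in Z$ for $j\ne k$. A *$c$-twisted bundle* on $X$ is a principal $G$-bundle $P$ on $\mathbb R\times\mathbb R^3$ with lifts $\hat e_j$ of the translations by $e_j$ such that $[\hat e_j,\hat e_k]=c_{jk}$. Connections and gauge transformations are required to be invariant under the $\hat e_j$, so $\operatorname{ad}P$ and the curvature descend to $X$. For trivial $c$ this is a $G$-bundle on $X$. Allowing a nontrivial *flux* $c$ accounts for all bundles whose structure group is a quotient of $G$.

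An *instanton* is a connection $A$ with $F(A)=-*F(A)$. It is *$L^2$-finite* if $F(A)\in L^2(X)$, and *irreducible* if $\operatorname{ad}P$ has no nonzero parallel section. Let $(\ ,\ )$ be the invariant bilinear form on $\mathfrak g_{\mathbb C}$ with $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$. The *charge* of a connection is
$$\kappa(A)=\frac1{8\pi^2}\int_X(F(A)\wedge F(A)),$$
which for an instanton equals $\|F(A)\|_{L^2}^2/8\pi^2$.

Flat twisted connections on $T^3$ are classified by the space $\mathcal T_c$ of conjugacy classes of triples $a=(a_1,a_2,a_3)\in G^3$ with $[a_j,a_k]=c_{jk}$. An $L^2$-finite instanton has limits $a_\pm\in\mathcal T_c$ as $t\to\pm\infty$, and its charge satisfies
$$\kappa\equiv CS(a_+)-CS(a_-)\pmod{\mathbb Z},\tag{1}$$
where $CS$ is the Chern–Simons invariant. In this paper we show that, apart from one exception, all data $(a_-,a_+,\kappa)$ with $\kappa>0$ satisfying (1) come from an instanton.

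For unitary groups, these instantons have been studied through the Nahm transform. Van Baal [24] investigated $SU(2)$ instantons of charge one. Charbonneau [6] and Yoshino [26] constructed the transform to singular monopoles on the dual torus. Charbonneau and Hurtubise [7] proved that it is bijective for generic limits on a Riemannian product $S^1\times T^2$, and deduced existence and non-existence results.

For other groups there is a new phenomenon. Witten [25] found that $\mathcal T_c$ can be disconnected even without flux. Borel, Friedman and Morgan [3] classified its components and showed that they are distinguished by fractional values of $CS$. This suggests that there are instantons of fractional charge joining different components [15]. Maxfield and Sethi [16, §4.1] single out their existence as a question, and assume a positive answer in their construction of domain walls. They also report a proof in specific cases, which we have not seen. We answer the question in general.

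We do not use a Nahm transform to construct instantons. Yoshino [26, Theorem 5.11] associated holomorphic data with an instanton, which is one half of a Kobayashi–Hitchin correspondence. We go in the opposite direction, starting from explicit holomorphic $G_{\mathbb C}$-bundles.

### 1.1 Main result

There are three results.

- **(I)** For a dense set of pairs $(a_-,a_+)$ and every $\kappa>0$ satisfying (1), we write down holomorphic bundles with these limits and this charge. They carry irreducible instantons (Propositions 3.2 and 3.3, Theorem 4.1).
- **(II)** When the limits specialize to an arbitrary pair, these instantons lose no energy at the ends of $X$ (Proposition 5.1).
- **(III)** We determine all $(a_-,a_+,\kappa)$ for which an instanton exists (Theorems 5.2 and 6.1).

#### 1.1.1 Main result (I)

Choose a two-torus $E\subset T^3$ with no flux through it. Then $X$ is a complex surface fibered over a cylinder $\mathbb C_\tau/2\pi i\mathbb Z$ with fiber $E$. The parabolic construction of Friedman, Morgan and Witten [12, 13] parametrizes semistable $G_{\mathbb C}$-bundles on $E$ by the nonzero vectors of a graded vector space $\mathbb H$. We define subspaces $\mathbb H_\theta\subset\mathbb H$ for $\theta\in\mathbb R$, and show that a generic point of $\mathcal T_c$ is represented by a vector in one of them. A finite sum
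$$v(\tau)=\sum_{\theta_-\le\theta\le\theta_+}e^{\theta\tau}\cdot v_\theta,\qquad v_\theta\in\mathbb H_\theta,$$
defines a bundle on $X$. Its limits are represented by the two extreme coefficients, and its charge is $\theta_+-\theta_-$.

#### 1.1.2 Main result (II)

The energy of an instanton along a fiber is, up to a negative constant, the Laplacian in $\tau$ of the logarithm of a regularized determinant. Since we know all the fibers holomorphically, we know where this determinant vanishes. This gives a uniform bound on $\int_X|t|\,|F|^2$, and confines bubbling to the zeros of $v$.

#### 1.1.3 Main result (III)

We call $(G,c,a_\pm,\kappa)$ *exceptional* if $G$ is isomorphic to $SU(N)$ or $Sp(N)$, the flux is trivial, $\kappa=1$, and $a_+=a_-$.

**Theorem 1.1.** *Let $a_\pm\in\mathcal T_c$ and $\kappa>0$. There is an $L^2$-finite instanton on $\mathbb R\times T^3$ with limits $a_\pm$ and charge $\kappa$ if and only if (1) holds and the data are not exceptional. It can be chosen irreducible if $\kappa>1$, or if the pair $(a_-,a_+)$ is generic (Definition 2.3).*

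Together with the values of $CS$ found in [3], this gives the following.

**Corollary 1.2.** *Any two points in different components of $\mathcal T_c$ are joined by an $L^2$-finite instanton. For trivial flux and any flat metric, the least charge of a non-flat $L^2$-finite instanton is as follows.*

| $SU(N),\ Sp(N)$ | $Spin(N)\ (N\ge7),\ G_2$ | $F_4,\ E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| $1$ | $1/2$ | $1/6$ | $1/12$ | $1/30$ |

### Remark

For $SU(N)$ without flux, Theorem 1.1 overlaps with [7]. The exception is the analogue of the absence of charge one instantons on $T^4$ [5].

The use of the parabolic construction in families, to produce bundles on elliptic fibrations, comes from [13]. Finite Fourier sums such as $v(\tau)$ appear in Givental's model of loop spaces, which was applied to weighted projective spaces in [8]. Section 4 follows the method of Donaldson [9], Uhlenbeck–Yau [23] and Simpson [22]. Related existence theorems for vector bundles on non-compact manifolds are in [7, 14, 17].

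## 2 Preliminary

Let $T\subset G$ be a maximal torus with Lie algebra $\mathfrak t$ and Weyl group $W$. Let $g_0=1,g_1,\dots,g_r$ be the coroot integers, that is, the coefficients of the linear relation among the coroots of the extended Dynkin diagram. They all equal $1$ exactly when $G$ is $SU(N)$ or $Sp(N)$. The letter $C$ denotes positive constants.

### 2.1 Flat connections and limits of instantons

For a triple $a$, let $P_a$ be the product bundle with $\hat e_j(p,g)=(p+e_j,a_jg)$ and the product connection.

**Theorem 2.1** ([3, Theorems 1.5.1 and 1.8.1]). *The function $CS$ is well defined modulo $\mathbb Z$ on isomorphism classes of $c$-twisted connections on $T^3$. The compact space $\mathcal T_c$ has finitely many components, and $CS$ takes distinct constant values on them. For trivial $c$, these values are the rational numbers whose denominator divides some $g_j$.*

The next lemma is a form of the finite length theorem of Morgan, Mrowka and Ruberman [18]. We include a proof because we need uniform constants. Let $d$ be the $L^2$-distance between gauge orbits on $T^3$, and write $A_t=A|_{\{t\}\times T^3}$.

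**Lemma 2.2.** *There are $\varepsilon_0,\nu,C>0$ with the following property. If $A$ is an instanton on $[0,\infty)\times T^3$ with $\mathcal E=\|F(A)\|_{L^2}^2\le\varepsilon_0$, then $A_t$ converges smoothly modulo gauge to some $a\in\mathcal T_c$, and $d(A_1,a)\le C\mathcal E^\nu$.*

*Proof.* Let $\Gamma$ be flat, and let $B=\Gamma+\omega+\omega'$ be a nearby connection in Coulomb gauge. Here $\omega$ is harmonic and $\omega'$ is orthogonal to the harmonic forms. Harmonic forms are parallel. Hence $[\omega\wedge\omega]$ is harmonic, while $d_\Gamma\omega'$ and $[\omega\wedge\omega']$ are orthogonal to the harmonic forms. It follows that
$$\|\omega'\|_{L^2_1}+\|[\omega\wedge\omega]\|_{L^2}\le C\|F(B)\|_{L^2},\qquad CS(B)-CS(\Gamma)=q(\omega)+O(\|\omega'\|^2_{L^2_1}),$$
where $q$ is a cubic polynomial with gradient proportional to $*[\omega\wedge\omega]$. The Łojasiewicz inequality for $q$ gives
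$$|CS(B)-CS(\Gamma)|\le C\|F(B)\|_{L^2}^{p}\quad\text{for some }1<p\le2 .$$

For small $\varepsilon_0$, Uhlenbeck compactness places every $A_t$ with $t\ge1$ in one of finitely many such neighborhoods, up to gauge. Let $\mathcal E(t)$ be the energy on $[t,\infty)\times T^3$. Some sequence of slices converges to a flat connection, so $CS(A_t)+\mathcal E(t)/8\pi^2$ is one of the finitely many values of $CS$ on $\mathcal T_c$. As $\mathcal E(t)$ is small, this value is $CS(\Gamma)$. Thus
$$\mathcal E(t)\le C\|F(A_t)\|^p,\qquad \mathcal E'(t)=-2\|F(A_t)\|^2 .$$
In temporal gauge, $\|\partial_tA_t\|=\|F(A_t)\|\le -C\mathcal E^{-1/p}\mathcal E'$ as long as $\mathcal E(t)>0$. Integration bounds the length of the path $(A_t)_{t\ge1}$ by $C\mathcal E^{1-1/p}$. Compactness then gives smooth convergence modulo gauge. ∎

### 2.2 The complex structure and generic pairs

The flux is a homomorphism $\bigwedge^2\Lambda_3\cong\mathbb Z^3\to Z$. Since $Z$ is generated by at most two elements, the kernel contains a primitive vector. A change of basis of $\Lambda_3$ only replaces the $\hat e_j$ by words in them. We may therefore assume $c_{12}=1$.

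Let $\Pi$ be the plane spanned by $e_1,e_2$, and let $x$ be the signed distance from $\Pi$ in $\mathbb R^3$. Rescale the metric so that $x(e_3)=2\pi$. Give $\mathbb R\times\mathbb R^3$ the orthogonal complex structure, compatible with the orientation, for which $\tau=t+ix$ is complex linear. A connection is an instanton exactly when its curvature has type $(1,1)$ and $\Lambda F=0$, where $\Lambda$ is contraction with the Kähler form.

The plane $\Pi$ is a complex line, with coordinate $w$, and $E=\Pi/(\mathbb Ze_1+\mathbb Ze_2)$ is an elliptic curve. For $\tau\in\mathbb C$, let $E_\tau$ be the corresponding level set modulo $e_1,e_2$. It is a copy of $E$, on which a twisted bundle restricts to an ordinary bundle. Translations act trivially on $\operatorname{Pic}^0(E)$, so $\operatorname{Pic}^0(E_\tau)=\operatorname{Pic}^0(E)$ canonically.

Since $G$ is simply connected, every commuting pair is conjugate into $T$. We call $(a_1,a_2)\in T^2$ *nondegenerate* if no root is trivial on both entries. We use the same word for the associated flat $G_{\mathbb C}$-bundle $\xi$ on $E$, and for a triple $a$ whose first two entries are nondegenerate. For such a triple, $a_3$ normalizes $T$. Let $\mathfrak s(a)\subset\mathfrak t$ be the fixed space of $\operatorname{Ad}a_3$.

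For $0\ne u\in i\mathfrak t$, let $\chi_u$ be the sum of the roots $\beta$ with $\beta(u)<0$. These are finitely many characters of $T$, and $\chi_u(u)<0$. Each gives a line bundle $\chi_u(\xi)\in\operatorname{Pic}^0(E)$. Put
$$\mathcal R(a)=\{\chi_u(\xi)\mid 0\ne u\in i\mathfrak s(a)\}.$$

**Definition 2.3.** A pair $(a_-,a_+)$ is *generic* if both triples are nondegenerate and $\mathcal R(a_-)\cap\mathcal R(a_+)=\emptyset$.

**Lemma 2.4.** *Generic pairs are dense in $\mathcal T_c\times\mathcal T_c$.*

*Proof.* Let $S$ be a maximal torus of the centralizer of $a$, and consider the triples $(a_1s_1,a_2s_2,a_3)$ with $s_j\in S$. Diagonalize $\operatorname{Ad}a_1$, $\operatorname{Ad}a_2$ and $\operatorname{Ad}S$ simultaneously. We see that, for a dense set of $(s_1,s_2)$, the vectors fixed by the first two entries form the Lie algebra $\mathfrak h$ of vectors fixed by $a_1$, $a_2$ and $S$.

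The fixed space of $\operatorname{Ad}a_3$ in $\mathfrak h$ is $\operatorname{Lie}S$, which is central in $\mathfrak h$. An automorphism of a nonzero compact semisimple Lie algebra has a nonzero fixed vector [4]. Hence $[\mathfrak h,\mathfrak h]=0$, and these triples are nondegenerate.

For a nondegenerate triple, $\operatorname{Lie}S=\mathfrak s(a)$, and each character in the definition of $\mathcal R(a)$ is nontrivial on $S$. A further small perturbation of $a_+$ of the same kind therefore moves $\mathcal R(a_+)$ off the finite set $\mathcal R(a_-)$. ∎

### 2.3 Semistable bundles on an elliptic curve

We recall some standard facts [11, 21]. A $G_{\mathbb C}$-bundle on $E$ is semistable exactly when its adjoint bundle is. The moduli space of semistable bundles up to S-equivalence is $\mathcal M=T^2/W$. Each class contains a unique flat unitary bundle, which lies in the closure of the complex gauge orbit of every member of the class. Semistability is an open condition on $\bar\partial$-operators, and the class in $\mathcal M$ depends continuously on the operator.

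**Lemma 2.5.** *Let $\xi$ be nondegenerate. Every $\bar\partial$-operator near $\bar\partial_\xi$ is carried to $\bar\partial_\xi+f\,d\bar w$ by a gauge transformation $\exp y$, for a unique small pair $(y,f)$ with $f\in\mathfrak t_{\mathbb C}$ and $\int_E(y,\mathfrak t_{\mathbb C})=0$. This pair depends holomorphically on the operator. Every bundle S-equivalent to $\xi$ is isomorphic to $\xi$.*

*Proof.* We have $H^0(\operatorname{ad}\xi)=\mathfrak t_{\mathbb C}$ and $H^1(\operatorname{ad}\xi)=\mathfrak t_{\mathbb C}\,d\bar w$, so the implicit function theorem applies. In particular, all bundles near $\xi$ are flat unitary, which gives the last claim. ∎

For a simple root $\alpha$, let $\varpi\in i\mathfrak t$ be its fundamental coweight and $\chi_0$ its fundamental weight. Let $L\subset G_{\mathbb C}$ be the centralizer of $\varpi$, and let $\mathfrak u$ be the sum of the positive eigenspaces of $\operatorname{ad}\varpi$. Put $U=\exp\mathfrak u$.

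**Theorem 2.6** (Friedman–Morgan [12]). *There is a long simple root $\alpha$ with the following properties.*

1. *For each line bundle of degree $-1$ on $E$ there is, up to isomorphism, a unique semistable $L$-bundle $\eta$ such that $\chi_0(\eta)$ is that line bundle. It is stable.*
2. *The set $H^1(E,U(\eta))$ is an affine space of dimension $r+1$, on which $\varpi$ acts with weights $g_0,\dots,g_r$.*
3. *Its nonzero points define semistable $G_{\mathbb C}$-bundles. The induced map from the weighted projective space to $\mathcal M$ is an isomorphism.*

Fix $\alpha$ and $\eta$. By [21], $\eta$ has a unitary connection $B_\eta$ with constant central curvature, unique up to isomorphism. Write $\int_EF(B_\eta)=-2\pi i\mu$, so that $\mu\in\mathbb R\varpi$ and $\chi_0(\mu)=-1$. Then $\mu+\alpha^\vee$ lies in the span of the other simple coroots, which are orthogonal to $\varpi$. As $\alpha$ is long,
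$$(\varpi,\mu)=-(\varpi,\alpha^\vee)=-1.\tag{2}$$

Let $\mathbb H$ be the space of harmonic $(0,1)$-forms with values in $\mathfrak u(\eta)$. This bundle has no holomorphic sections. Induction on the grading of $\mathfrak u$ shows that every class in $H^1(E,U(\eta))$ has a unique representative in $\mathbb H$.

For $v\in\mathbb H$, let $\xi_v$ be the $G_{\mathbb C}$-bundle with operator $\bar\partial_\eta+v$. The bundle $\xi_0$ is unstable. For $v\neq0$, let $[v]\in\mathcal M$ be the class of $\xi_v$. We write $e^\zeta\cdot v=\operatorname{Ad}(\exp\zeta\varpi)v$ for the weighted action of $\mathbb C^*$.

### 2.4 Determinants

Let $M$ be a flat unitary line bundle on $E$. For a connection on a $G$-bundle over $E$, consider the zeta-regularized determinant of $\bar\partial^*\bar\partial$ on the complexified adjoint bundle tensored with $M$. We take it to be zero when there is a kernel. It is a continuous, gauge invariant function of the connection in the $C^\infty$ topology [20].

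If the bundle is semistable, the determinant is nonzero for all but finitely many $M$. If it is unstable, the determinant vanishes for every $M$, by Riemann–Roch.

For an instanton $A$ on $X$, let $\varphi_A(\tau)\in[-\infty,\infty)$ be the logarithm of this determinant on $E_\tau$. It has period $2\pi i$.

**Proposition 2.7.** *Either $\varphi_A\equiv-\infty$, or $\varphi_A$ is finite outside a discrete set. Where it is finite,*
$$(\partial_t^2+\partial_x^2)\varphi_A=-c_0\int_{E_\tau}|F(A)|^2,\tag{3}$$
*with $c_0>0$ depending only on $G$ and the metric.*

*Proof.* The covering of $X$ on which $\tau$ is single valued is biholomorphic to $\mathbb C\times E$. The determinant is the squared Quillen norm of the canonical holomorphic section of the inverse determinant of cohomology along the fibers. By [2, Theorem 0.1], the first Chern form of this line bundle is the fiber integral of $-\operatorname{ch}_2(\operatorname{ad}A)$. For an instanton, the latter form is a fixed positive multiple of $|F(A)|^2d\mathrm{vol}$. ∎

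## 3 Holomorphic bundles on $\mathbb R\times T^3$

### 3.1 Construction of the bundles

Pull $\eta$ back to $\Pi$, where it carries commuting lifts $\hat e_1,\hat e_2$. Multiplying these by central elements gives another stable $L$-bundle of degree $-1$. Translations act transitively on $\operatorname{Pic}^{-1}(E)$, so by Theorem 2.6 this bundle is a translate of $\eta$. Hence the pullback of $(\eta,B_\eta)$ has a unitary automorphism $\gamma$, covering a translation $w\mapsto w+b$, such that
$$[\hat e_j,\gamma]=c_{j3}\qquad(j=1,2).$$
Extend $w$ to the complex linear function on $\mathbb R\times\mathbb R^3$ with $w(e_3)=b$. Translation by $e_3$ is then $(\tau,w)\mapsto(\tau+2\pi i,w+b)$. The coordinates $\tau,w$ need not be orthogonal.

The automorphism $\gamma$ acts unitarily on $\mathbb H$ and commutes with the weighted action. For $\theta\in\mathbb R$, put
$$\gamma_\theta=\exp(-2\pi i\theta\varpi)\,\gamma,\qquad \mathbb H_\theta=\{v\in\mathbb H\mid\gamma_\theta v=v\}.$$
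Choose a basis of common eigenvectors of $\gamma$ and $\varpi$. The set $\Theta_j$ of all $\theta$ for which the $j$-th basis vector lies in $\mathbb H_\theta$ is a coset of $g_j^{-1}\mathbb Z$.

Take $\theta_-<\theta_+$ and vectors $v_\theta\in\mathbb H_\theta$ for $\theta_-\le\theta\le\theta_+$, with $v_\pm:=v_{\theta_\pm}\ne0$. The finite sum
$$v(\tau)=\sum_\theta e^{\theta\tau}\cdot v_\theta\tag{4}$$
is holomorphic and satisfies $v(\tau+2\pi i)=\gamma v(\tau)$.

Pull $\eta\times_LG_{\mathbb C}$ back to $\mathbb C^2$ by $w$, and give it the integrable operator $\bar\partial_\eta+v(\tau)$. Let $\hat e_3$ act by $\gamma$ together with $\tau\mapsto\tau+2\pi i$. This defines a $c$-twisted holomorphic $G_{\mathbb C}$-bundle $\mathcal P(v)$ on $X$, whose restriction to $E_\tau$ is $\xi_{v(\tau)}$.

### 3.2 Asymptotic behavior

**Definition 3.1.** A twisted holomorphic bundle is *asymptotic* to a nondegenerate triple $a$ at $\pm\infty$ if, for $\pm t\gg0$, it is isomorphic to the complexification of $P_a$ with the operator $\bar\partial+f(\tau)d\bar w$. Here $f$ is holomorphic, takes values in $\mathfrak t_{\mathbb C}$, and decays exponentially in $|t|$.

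**Proposition 3.2.** *Let $a$ be nondegenerate. There are $\theta\in\mathbb R$ and a unit vector $v_*\in\mathbb H_\theta$ with the following property, for either sign. If $\theta_\pm\in\theta+\mathbb Z$ and $v_\pm=v_*$ in (4), then $\mathcal P(v)$ is asymptotic to $a$ at $\pm\infty$.*

In this situation we say that $(\theta_\pm,v_\pm)$ *represents* $a$.

*Proof.* Let $\xi$ be the flat bundle defined by $(a_1,a_2)$. By Theorem 2.6 and Lemma 2.5, we can identify $\xi$ with $\xi_{v_*}$ for a unit vector $v_*$. The group $\operatorname{Aut}\xi$ is the centralizer of $(a_1,a_2)$ in $G_{\mathbb C}$, so $W_\xi=\operatorname{Aut}\xi/T_{\mathbb C}$ is a subgroup of $W$.

The map $(w,g)\mapsto(w+b,a_3g)$ is an automorphism of the pullback of $\xi$. It has the same commutators with $\hat e_1,\hat e_2$ as $\gamma$. Composing $\gamma$ with its inverse gives $\xi_{v_*}\cong\xi_{\gamma v_*}$. By Theorem 2.6, $\gamma v_*\in\mathbb C^*\cdot v_*$. Since $\gamma$ is unitary and the weights are positive, $v_*\in\mathbb H_\theta$ for some real $\theta$. In the flat trivialization of $\xi$ we then have
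$$\gamma_\theta(w,g)=(w+b,\mathsf ng),\qquad \mathsf n\in(\operatorname{Aut}\xi)\,a_3 .$$

We claim that $\theta$ can be chosen so that $\mathsf n\in T_{\mathbb C}a_3$. Let $K\subset\operatorname{Aut}\xi$ be the finite group of elements $\exp(2\pi i\theta'\varpi)$ that fix $v_*$. It suffices to show that $K\to W_\xi$ is surjective.

Lemma 2.5 gives holomorphic maps $y(v')$ and $f(v')$ for $v'$ near $v_*$. By uniqueness, they are equivariant under $K$ and $\gamma_\theta$. Let $\Sigma$ be a small $K$-invariant slice at $v_*$ for the proper action of $\mathbb C^*$ on $\mathbb H\setminus0$.

Suppose $v',v''\in\Sigma$ and $f(v'')\in W_\xi f(v')$. Then $\xi_{v'}\cong\xi_{v''}$, so $v''\in Kv'$ by Theorem 2.6. In particular, $f:\Sigma\to\mathfrak t_{\mathbb C}$ has finite fibers. Both spaces have dimension $r$, so $f$ is open. Given $\sigma\in W_\xi$, choose a small $z\in\mathfrak t_{\mathbb C}$ with trivial stabilizer in $W$, and write $z=f(v')$ and $\sigma z=f(v'')$. Then $v''=kv'$ for some $k\in K$, and $\sigma z=kz$. Thus $k$ maps to $\sigma$, which proves the claim. Adding an integer to $\theta$ multiplies $\mathsf n$ by an element of $Z\subset T$, so the claim holds throughout $\theta+\mathbb Z$.

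Now consider $\mathcal P(v)$ on the given end, and write $\theta=\theta_\pm$. We apply three gauge transformations.

First, $\exp(-\theta\tau\varpi)$ replaces $\gamma$ by $\gamma_\theta$, and $v(\tau)$ by $\tilde v(\tau)=e^{-\theta\tau}\cdot v(\tau)$. This function converges exponentially to $v_*$ and satisfies $\tilde v(\tau+2\pi i)=\gamma_\theta\tilde v(\tau)$.

Second, $\exp y(\tilde v(\tau))$ is holomorphic in $\tau$ and commutes with the $\hat e_j$. It gives the operator $\bar\partial+f(\tilde v(\tau))d\bar w$, with the $\hat e_j$ acting by $a_1,a_2,\mathsf n$.

Third, $\operatorname{Ad}\mathsf n$ has finite order on $\mathfrak t_{\mathbb C}$. We can therefore write
$$a_3=\exp\bigl(2\pi iz+z'-\operatorname{Ad}(\mathsf n)z'\bigr)\,\mathsf n,\qquad z,z'\in\mathfrak t_{\mathbb C},\quad\operatorname{Ad}(\mathsf n)z=z .$$
The transformation $\exp(\tau z+z')$ preserves the operator, $a_1$ and $a_2$. It replaces $\mathsf n$ by $a_3$. ∎

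### 3.3 The charge

Let $\mathcal P$ be asymptotic to $a_\pm$ at $\pm\infty$, with chosen isomorphisms on the ends. Take a reduction $P$ to $G$ that agrees with $P_{a_\pm}$ on the ends, and let $A_0$ be its Chern connection. On the ends, $A_0$ is flat along each $E_\tau$, and it converges exponentially to $a_\pm$ with all derivatives. We put $\kappa(\mathcal P)=\kappa(A_0)$. This number satisfies (1).

**Proposition 3.3.** *If $(\theta_\pm,v_\pm)$ represent $a_\pm$, then $\kappa(\mathcal P(v))=\theta_+-\theta_-$ for the isomorphisms constructed above.*

*Proof.* By Stokes' theorem, we may compute the charge with any $G_{\mathbb C}$-connection that equals the flat connection of $P_{a_\pm}$ far out on each end. The second gauge transformation above extends to $X$ after cutting off $y$, so we may ignore it.

In the gauge where $\hat e_3$ acts by $\gamma_\theta$, the flat connection is then $B+z\,d\tau$. Here $B$ is the flat connection of $\xi$, and $z$ is $B$-parallel. Moving inward, with cutoff functions $\psi(t)$, we pass to $B$ through $B+\psi z\,d\tau$, and then to $B_\eta$ through $B_\eta+\psi(B-B_\eta)$.

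Both interpolations are invariant under the $\hat e_j$, and both have $(F\wedge F)=0$. Indeed, the curvature of the first is a multiple of $dt\wedge d\tau$, and the second is pulled back from the three-dimensional $(t,w)$-space.

In the original gauge we have reached $B_\eta-\theta_\pm\varpi\,d\tau$. Join these by $B_\eta-\rho(t)\varpi\,d\tau$, where $\rho$ goes from $\theta_-$ to $\theta_+$. The curvature is $F(B_\eta)-i\rho'\varpi\,dt\wedge dx$. By (2), the charge is
$$\frac{2}{8\pi^2}\,(-2\pi i)(\theta_+-\theta_-)\,(\varpi,-2\pi i\mu)=\theta_+-\theta_-.\qquad∎$$

## 4 Construction of instantons

In this section, $\mathcal P$ is asymptotic to a generic pair $(a_-,a_+)$. We take $P$ and $A_0$ as in Section 3.3, and write $\nabla=\nabla_{A_0}$.

**Theorem 4.1.** *There is an irreducible $L^2$-finite instanton with limits $a_\pm$ and charge $\kappa(\mathcal P)$ whose holomorphic bundle is isomorphic to $\mathcal P$.*

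Genericity enters only through the following lemma.

**Lemma 4.2.** *Let $0\ne u_\pm\in i\mathfrak s(a_\pm)$. No coherent subsheaf $\mathcal F\subset\operatorname{ad}\mathcal P$ agrees on both ends with the sum of the negative eigenspaces of $\operatorname{ad}u_\pm$.*

*Proof.* Such a sheaf gives a holomorphic map
$$\mathbb C/2\pi i\mathbb Z\to\operatorname{Pic}^0(E),\qquad\tau\mapsto(\det\mathcal F)|_{E_\tau}.$$
Its limits at the two ends lie in $\mathcal R(a_\pm)$. It therefore extends to $\mathbb P^1$ and is constant. This contradicts $\mathcal R(a_-)\cap\mathcal R(a_+)=\emptyset$. ∎

### 4.1 The Dirichlet problem

Let $h_0$ be the metric on $\operatorname{ad}\mathcal P$ defined by $P$, and put $X_R=[-R,R]\times T^3$ for $R>2$. Donaldson [9, Theorem 1] proved that, on a compact Kähler manifold with nonempty boundary, every boundary metric on a holomorphic vector bundle extends to a metric with $\Lambda F=0$. Let $h_R$ be this metric on $\operatorname{ad}\mathcal P|_{X_R}$, with boundary value $h_0$.

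**Lemma 4.3.** *We have $h_R=h_0e^{\operatorname{ad}s_R}$ for a section $s_R$ of $i\operatorname{ad}P$.*

*Proof.* Write $h_R=h_0e^H$. The function $\operatorname{tr}H$ is harmonic and vanishes on the boundary, so it is zero.

Let $\mathsf{br}$ be the Lie bracket, viewed as a holomorphic tensor. At each point, the function $\lambda\mapsto|\mathsf{br}|^2_{h_0e^{\lambda H}}$ is convex, and it is strictly convex unless $H$ is a derivation. Its derivative at $0$ is the pairing of $H$ with an $\operatorname{Ad}G$-invariant endomorphism of $\mathfrak g_{\mathbb C}$. That endomorphism is scalar, so the derivative vanishes. Hence $|\mathsf{br}|_{h_R}\ge|\mathsf{br}|_{h_0}$, with equality only if $H$ is a derivation.

On the other hand, $|\mathsf{br}|^2_{h_R}$ is subharmonic and equals the constant $|\mathsf{br}|_{h_0}^2$ on the boundary. So equality holds everywhere. Every Hermitian derivation of $\mathfrak g_{\mathbb C}$ is $\operatorname{ad}s$ for some $s\in i\mathfrak g$. ∎

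Put $m_R=1+\sup|s_R|$ and $u_R=s_R/m_R$. We derive two estimates with constants independent of $R$.

The function $q=\log(\operatorname{tr}e^{\operatorname{ad}s_R}/\dim G)$ is nonnegative, vanishes on $\partial X_R$, and satisfies $C^{-1}|s_R|-C\le q\le C|s_R|$. By [22, Lemma 3.1], it also satisfies
$$\Delta q\ge-C|\Lambda F(A_0)|\ge-Ce^{-\delta|t|}$$
for some $\delta>0$, where $\Delta=\sum\partial_\mu^2$. Thus $q+C'e^{-\delta|t|}$ is subharmonic on $|t|\ge1$. The maximum principle there, and the mean value inequality on $X_1$, give
$$m_R\le C+C\int_{X_2}|s_R|.\tag{5}$$

Next, put $\Psi_m(\lambda)=\int_0^me^{y\lambda}dy$. For $s=s_R$ we have
$$\Lambda F(A_0)+\Lambda\bar\partial(e^{-s}\partial_{A_0}e^{s})=0,\qquad e^{-s}\partial_{A_0}e^s=\int_0^1e^{-y\operatorname{ad}s}\,\partial_{A_0}s\,dy .$$
Pair the equation with $s$, integrate by parts, and divide by $m_R$. Since $\partial_{A_0}s$ is the adjoint of $\bar\partial s$, and $\Lambda F(A_0)\in L^1$, we obtain
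$$\int_{X_R}\bigl\langle\Psi_{m_R}(\operatorname{ad}u_R)\bar\partial u_R,\bar\partial u_R\bigr\rangle\le C.\tag{6}$$
As $m_R\ge1$ and $|u_R|\le1$, this implies $\|\nabla u_R\|_{L^2(X_R)}\le C$.

### 4.2 Proof of Theorem 4.1

**Lemma 4.4.** *The numbers $m_R$ are bounded as $R\to\infty$.*

We first deduce the theorem. By the interior estimate of Bando and Siu ([1, Proposition 1], [14, Appendix C]), a uniform bound on $s_R$ gives uniform interior bounds on all its derivatives. A subsequence therefore converges smoothly on compact sets to a solution $s$ on $X$. All derivatives of $s$ are bounded, and $\nabla s\in L^2(X)$. Hence $\nabla s\to0$ with all derivatives as $|t|\to\infty$.

Let $A$ be the connection on $P$ with $(0,1)$-part $e^{s/2}\bar\partial_{A_0}e^{-s/2}$. It is an instanton, and $A-A_0\to0$ with all derivatives at both ends. So its limits are $a_\pm$. By the Chern–Simons transgression formula,
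$$\int_{X_R}|F(A)|^2=\int_{X_R}(F(A)\wedge F(A))\longrightarrow8\pi^2\kappa(A_0).$$

A nonzero $A$-parallel section of $i\operatorname{ad}P$ would give a holomorphic section $u$ of $\operatorname{ad}\mathcal P$ that is semisimple with constant real eigenvalues. Far out on the ends, the fibers are nondegenerate, so $u$ takes values in $i\mathfrak t$. It is then constant on each end, and fixed by $\operatorname{Ad}a_{\pm,3}$. Its negative eigenspaces contradict Lemma 4.2. Thus $A$ is irreducible. ∎

*Proof of Lemma 4.4.* Suppose $m_R\to\infty$ along a sequence $R\to\infty$. After passing to a subsequence, $u_R\to u$ weakly in $L^2_{1,\mathrm{loc}}$ and almost everywhere. The section $u$ is bounded, $\nabla u\in L^2(X)$, and $u\neq0$ by (5).

The function $\Psi_m$ increases with $m$. By (6) and weak lower semicontinuity,
$$\int_X\langle\Psi_m(\operatorname{ad}u)\bar\partial u,\bar\partial u\rangle\le C\quad\text{for every }m.$$
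Since $\Psi_m(\lambda)\to\infty$ for $\lambda\ge0$, the form $\bar\partial u$ takes values in the negative eigenspaces of $\operatorname{ad}u$. Consequently $\bar\partial\operatorname{tr}(\operatorname{ad}u)^k=0$ for all $k$. These functions are real, so $\operatorname{ad}u$ has constant eigenvalues.

Let $\pi_\lambda$ be the projection onto the eigenspaces with eigenvalue at most $\lambda$. It is a polynomial in $\operatorname{ad}u$, so $\nabla\pi_\lambda\in L^2(X)$. Write $\bar\partial u=[y,u]$ with $y$ in the negative eigenspaces. Then $\bar\partial\pi_\lambda=[\operatorname{ad}y,\pi_\lambda]$, and so $(1-\pi_\lambda)\bar\partial\pi_\lambda=0$.

We apply the local regularity theorem of Uhlenbeck and Yau [23, §7] (see also [19]). It says that such an $L^2_{1,\mathrm{loc}}$ projection is smooth outside an analytic set of codimension two, here a discrete set, and is the projection onto a saturated coherent subsheaf $\mathcal F_\lambda$.

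Far out on the ends, $A_0$ is flat on $E_\tau$. For $\tau$ outside a discrete set, the degree of $\mathcal F_\lambda$ on $E_\tau$ is therefore a fixed negative multiple of $\int_{E_\tau}|\bar\partial_{E}\pi_\lambda|^2$. The degree is independent of $\tau$, and $\nabla\pi_\lambda\in L^2(X)$, so it is zero. Hence all $\pi_\lambda$, and with them $u$, are parallel along these fibers.

By nondegeneracy, $u$ takes values in $i\mathfrak t$ there. Only finitely many elements of $i\mathfrak t$ have the given eigenvalues, so $u$ is a nonzero constant $u_\pm$ on each end. Invariance under $\hat e_3$ gives $u_\pm\in i\mathfrak s(a_\pm)$. For $\lambda<0$ close to $0$, the sheaf $\mathcal F_\lambda$ contradicts Lemma 4.2. ∎

## 5 Instantons with arbitrary limits

Let $a_\pm\in\mathcal T_c$ and $\kappa>0$ satisfy (1).

Suppose first that the pair is generic. Choose $(\theta_\pm,v_\pm)$ representing $a_\pm$, with $\theta_-<\theta_+$. By Proposition 3.3, $\theta_+-\theta_-\equiv\kappa$ modulo $\mathbb Z$. After shifting $\theta_+$ by an integer, we have $\theta_+-\theta_-=\kappa$. For any choice of the intermediate coefficients in (4), Theorem 4.1 gives an irreducible instanton with the required limits and charge.

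In general, choose generic pairs $a^n_\pm\to a_\pm$ in the same components, using Lemma 2.4. Represent them by $(\theta^n_\pm,v^n_\pm)$ with $\theta_+^n-\theta_-^n=\kappa$. There are only finitely many $\theta$ modulo $\mathbb Z$ with $\mathbb H_\theta\ne0$. We may thus assume that $\theta_\pm^n=\theta_\pm$ are constant and that the unit vectors $v_\pm^n$ converge to $v_\pm$.

Choose intermediate coefficients $v_\theta$, for $\theta_-<\theta<\theta_+$, independently of $n$. We specify them in Section 5.2. We obtain sums $v_n(\tau)\to v(\tau)$ of the form (4), and instantons $A_n$ on $\mathcal P(v_n)$ with limits $a_\pm^n$ and charge $\kappa$.

### 5.1 Convergence

We apply Uhlenbeck's compactness and removable singularity theorems [10, §4.4] to the associated $G/Z$-bundles. Such a bundle has only finitely many twisted lifts to $G$, so we may assume that the lifts agree. After passing to a subsequence, $A_n$ converges modulo gauge to an $L^2$-finite twisted instanton $A_\infty$ on $X$. The convergence is smooth on compact sets away from finitely many points $p_l$, and
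$$|F(A_n)|^2\rightharpoonup|F(A_\infty)|^2+8\pi^2\sum_lk_l\delta_{p_l},\qquad k_l\in\mathbb Z_{>0}.$$

**Proposition 5.1.**

1. *The limits of $A_\infty$ are $a_\pm$, and $\kappa(A_\infty)+\sum_lk_l=\kappa$.*
2. *If $p_l\in E_{\tau_0}$, then $v(\tau_0)=0$.*
3. *The bundle $A_\infty|_{E_\tau}$ is semistable for $\tau$ outside a discrete set. Suppose it is semistable, $E_\tau$ contains no $p_l$, and $\tau_n\to\tau$. Then $v_n(\tau_n)\ne0$ for large $n$, and $[v_n(\tau_n)]$ converges to its class in $\mathcal M$.*

*Proof.* By Lemma 2.2, $A_\infty$ has a flat limit at $+\infty$. Choose $M$ so that the determinant of Section 2.4 is nonzero both for the restriction of this limit to $E$ and for $\xi_{v_+}$. Only finitely many $M$ are excluded. Write $\varphi_n=\varphi_{A_n}$ and $\varphi_\infty=\varphi_{A_\infty}$.

(1) We have $e^{-\theta_+\tau}\cdot v_n(\tau)=v_+^n+O(e^{-\delta t})$, uniformly in $n$. Hence there is an $R$ such that $\varphi_\infty$, and $\varphi_n$ for all large $n$, are finite on $t\ge R$. We may assume that no $p_l$ has $t\ge R-1$.

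Let $\bar\varphi_n(t)$ be the average of $\varphi_n$ over $x$. By (3), it is concave on $[R,\infty)$. As $t\to\infty$, it converges to the logarithm of the determinant for $a_+^n|_E$. This limit is finite, and by compactness it is bounded above independently of $n$. In particular, $\bar\varphi_n'(t)\to0$. Integrating (3) twice gives
$$\int_{t\ge R}(t-R)\,|F(A_n)|^2=C\bigl(\bar\varphi_n(\infty)-\bar\varphi_n(R)\bigr).$$
The right side is bounded, because $\bar\varphi_n(R)\to\bar\varphi_\infty(R)$. The same argument applies at $-\infty$, so
$$\int_X|t|\,|F(A_n)|^2\le C.$$

No energy escapes along the ends, which proves the charge formula. Lemma 2.2 also gives $d((A_n)_t,a^n_\pm)\le C|t|^{-\nu}$ for $\pm t\gg0$, uniformly in $n$. Letting first $n\to\infty$ and then $t\to\pm\infty$ identifies the limits of $A_\infty$.

(2) Suppose $v(\tau_0)\ne0$. Choose $M$ so that the determinant is also nonzero for $\xi_{v(\tau_0)}$. Take a small closed disc $D$ centered at $\tau_0$ with the following properties: $\varphi_n$ is finite on $D$ for large $n$, $\varphi_\infty$ is finite on $\partial D$, and no fiber over $D\setminus\{\tau_0\}$ contains any $p_l$.

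Then $\varphi_n$ is uniformly bounded below on $\partial D$. By (3), the nonnegative measures $-(\partial_t^2+\partial_x^2)\varphi_n$ converge to a measure with an atom at $\tau_0$. Green's representation formula gives, in the limit,
$$\varphi_\infty(\tau)\ge-C-C^{-1}\log|\tau-\tau_0|$$
near $\tau_0$. This is impossible, since $A_\infty$ is smooth and so $e^{\varphi_\infty}$ is continuous.

(3) The first assertion follows from $\varphi_\infty\not\equiv-\infty$ and Proposition 2.7. For the second, $A_n|_{E_{\tau_n}}$ converges smoothly to $A_\infty|_{E_\tau}$ and defines the bundle $\xi_{v_n(\tau_n)}$. Now use the openness of semistability and the continuity of the class in $\mathcal M$. ∎

### 5.2 Exclusion of bubbling

**Theorem 5.2.** *If the data are not exceptional, the intermediate coefficients can be chosen so that $A_\infty$ has limits $a_\pm$ and charge $\kappa$. If $\kappa>1$, they can be chosen so that $A_\infty$ is also irreducible.*

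*Proof.* By Proposition 5.1 (1), the first assertion follows once there are no points $p_l$. The $j$-th coordinate of $v$ has the form
$$v^j(\tau)=\sum_{\theta\in\Theta_j\cap[\theta_-,\theta_+]}z_{j,\theta}\,e^{g_j\theta\tau}.$$
It is an exponential times a polynomial in $e^\tau$. The coefficients with $\theta_-<\theta<\theta_+$ are free.

*The case $\kappa<1$.* There are no points $p_l$, because $k_l\ge1$.

*The case $\kappa>1$.* Every $\Theta_j$ meets $(\theta_-,\theta_+)$. So for each $\tau$, the value $v(\tau)\in\mathbb H$ is a surjective affine function of the free coefficients. The equation $v(\tau)=0$ imposes $r+1\ge2$ independent conditions, while $\tau$ is a single parameter. For almost all coefficients, $v$ therefore has no zeros. By Proposition 5.1 (2), there are then no points $p_l$.

For irreducibility, let $Y\subset\operatorname{Pic}^0(E)$ be the finite set of line bundles that occur in exterior powers of the complexified adjoint bundle of $a_+|_E$. Consider the nondegenerate bundles $\xi$ with $\chi_u(\xi)\notin Y$ for all $u\ne0$. They form a nonempty open subset of $\mathcal M$. Choose the coefficients so that, in addition, $[v(0)]$ lies in this subset. By Proposition 5.1 (3) and Lemma 2.5, some fiber of $A_\infty$ is isomorphic to such a bundle $\xi$.

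Suppose $u\ne0$ is an $A_\infty$-parallel section of $i\operatorname{ad}P$. The determinant of its negative eigenbundle is an $L^2$-finite instanton of rank one, so it is flat [26, Lemma 2.4]. Its restriction to $E_\tau$ is thus independent of $\tau$, and lies in $Y$, as we see by letting $t\to\infty$. On the fiber $\xi$, however, $u\in i\mathfrak t$ and the restriction is $\chi_u(\xi)\notin Y$. Hence $A_\infty$ is irreducible.

*The case $\kappa=1$.* If bubbling occurs, there is a single point $p_1$ and $A_\infty$ is flat. Then $a_+=a_-$, and all fibers of $A_\infty$ have the same class $\mathsf m\in\mathcal M$. By Proposition 5.1 (3), $[v(\tau)]=\mathsf m$ outside a discrete set. Hence $[v_+]=[v_-]=\mathsf m$.

Suppose some $\Theta_j$ meets $(\theta_-,\theta_+)$. Choose the coefficients so that $v^j\not\equiv0$. If $v_+^j$ and $v_-^j$ are both nonzero, take the intermediate coefficients of $v^j$ to be zero. In that case $g_j\ge2$, and $v^j$ has $g_j$ distinct zeros modulo $2\pi i$.

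Assume that bubbling occurs for this choice. Since $v^j\not\equiv0$, the $j$-th homogeneous coordinate of $\mathsf m$ is nonzero. Thus $v_\pm^j\neq0$, and $v^j$ has a zero $\tau_1$ with $p_1\notin E_{\tau_1}$. By Hurwitz's theorem, $v_n^j(\tau_n)=0$ for some sequence $\tau_n\to\tau_1$. Proposition 5.1 (3) now shows that the $j$-th coordinate of $\mathsf m$ vanishes, a contradiction.

Finally, suppose no $\Theta_j$ meets $(\theta_-,\theta_+)$. Then all $g_j$ equal $1$, so $G$ is $SU(N)$ or $Sp(N)$. Moreover, $\gamma_{\theta_-}$ fixes all of $\mathbb H$. It follows that every nondegenerate pair $(a_1,a_2)\in T^2$ is $W$-conjugate to $(c_{13}a_1,c_{23}a_2)$. For a general pair, this forces $c_{13}=c_{23}=1$. Bubbling also requires $a_+=a_-$, so it can occur only for exceptional data. ∎

## 6 Instantons of charge one

It remains to exclude the exceptional data. The defining representations of $SU(N)$ and $Sp(N)$ preserve the charge. The following theorem therefore completes the proof of Theorem 1.1.

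**Theorem 6.1.** *An $L^2$-finite instanton of charge one on a Hermitian vector bundle $V$ over $X$ cannot have isomorphic limits.*

We use two results of Yoshino.

- By [26, Corollary 3.4 and Remark 3.5], on each end there is a temporal gauge in which
$$A_k=\Gamma_{\pm,k}+N_{\pm,k}/t+O(|t|^{-1-\delta})\qquad(k=1,2,3).$$
The constant matrices $\Gamma_{\pm,k}$ commute with each other and with the $N_{\pm,k}$. The latter satisfy $N_1=[N_2,N_3]$ and its cyclic permutations.
- Let $D^\pm=\pm\partial_t+D_{A_t}$ be the Dirac operators, so that $D^-D^+=\nabla^*\nabla$. If neither limit has a trivial summand, then $D^\pm:L^2_1\to L^2$ are Fredholm and $\dim\ker D^-=\kappa$ [26, Theorems 3.13 and 3.14, Remark 3.15].

*Proof.* Suppose the limits are isomorphic. Removing flat line summands from $V$ preserves this property and the charge, so we may assume there are none. After tensoring with a flat line bundle, both limits contain the trivial line bundle. We may choose the gauges so that, on each end, the $\Gamma_{\pm,k}$ have a nonzero common kernel.

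Let $D^\pm_\varepsilon$ and $\nabla_\varepsilon$ be the operators of $A+i\varepsilon\,dx^3$. For small $\varepsilon>0$, we have $\dim\ker D_\varepsilon^-=1$. We will produce two independent elements of this kernel, one on each end.

On either end, take an irreducible summand of the representation $N_\pm$ inside the common kernel, of dimension $2j+1$. On spinors with values in it that are constant along $T^3$, the model for $D_\varepsilon^-$ is
$$-\partial_t+Q/t+\varepsilon\sigma,\qquad Q=\sum_k\operatorname{clif}(dx^k)N_{\pm,k},\quad\sigma=i\operatorname{clif}(dx^3).$$
The Weitzenböck formula for the model instanton, at $\varepsilon=0$, reads $Q^2+Q=j(j+1)$. So the eigenvalues of $Q$ belong to $\{j,-j-1\}$.

The operator $Q$ commutes with the diagonal action of $\mathfrak{su}(2)$. The two extreme weight vectors are therefore eigenvectors of $Q$. Their eigenvalues equal the expectation of $\operatorname{clif}(dx^3)N_{\pm,3}$, which has modulus $j$, so they equal $j$. These two vectors are also eigenvectors of $\sigma$, with opposite eigenvalues. Let $\phi_\pm$ be the one with $\sigma\phi_\pm=\mp\phi_\pm$. Then
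$$|t|^je^{-\varepsilon|t|}\phi_\pm$$
solves the model equation on that end.

Multiplying by fixed cutoff functions gives spinors $f_\pm$ on $X$ with disjoint supports. As $\varepsilon\to0$, they stay bounded on compact sets, while $\|f_\pm\|_{L^2}\to\infty$. Writing $\langle t\rangle=1+|t|$, we get
$$\|\langle t\rangle D^-_\varepsilon f_\pm\|\le C+C\|\langle t\rangle^{-\delta}f_\pm\|=o(\|f_\pm\|).\tag{7}$$

Since $V$ has no parallel section, it has none on $X_R$ for some $R$. On this compact set, $\|g\|\le C\|\nabla_\varepsilon g\|$ uniformly for small $\varepsilon$. Combining this with Kato's inequality and the one-dimensional Hardy inequality on the ends, we obtain, for $g\in L_1^2$,
$$\|\langle t\rangle^{-1}g\|\le C\|\nabla_\varepsilon g\|=C\|D_\varepsilon^+g\|.\tag{8}$$

Decompose $f_\pm=f_\pm^0+D_\varepsilon^+g_\pm$ orthogonally, with $f^0_\pm\in\ker D_\varepsilon^-$. By (7) and (8),
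$$\|D_\varepsilon^+g_\pm\|^2=\langle D_\varepsilon^-f_\pm,g_\pm\rangle\le o(\|f_\pm\|)\,\|D^+_\varepsilon g_\pm\|.$$
Hence $\|f_\pm-f_\pm^0\|=o(\|f_\pm\|)$. As $f_+$ and $f_-$ are orthogonal, $f_+^0$ and $f_-^0$ are linearly independent for small $\varepsilon$. This contradicts $\dim\ker D_\varepsilon^-=1$. ∎
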